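\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\la{\langle}
\def\ra{\rangle}
\def\dd{\,{\rm d}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\cM{\mathcal{M}}
\def\pf{\noindent\textbf{Proof:} }
\def\eop{\hfill$\Box$\medskip}

\begin{document}
\allowdisplaybreaks

\title{\Large\bf Eternal Solutions of the Boltzmann Equation with Soft Potentials: Finite Energy and Stationarity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(f_t)$ be a solution of the spatially homogeneous Boltzmann equation in $\R^d$, $d\ge2$, that is defined for all negative times. Villani conjectured that if its energy is finite, then it is a Maxwellian. This is known for hard potentials with angular cutoff. We prove it for soft potentials without cutoff, in the range $-4<\gamma<0$, for weak solutions that satisfy the entropy inequality. This covers every soft inverse power law in three dimensions. The entropy is not assumed to stay bounded in the past, and the energy is not assumed to be finite. In particular, the infinite-energy eternal solutions found by Bobylev and Cercignani for Maxwell molecules have no counterpart for soft potentials. The proof relies on test functions that resemble the backward iterates used in the Seneta--Heyde norming of branching processes.
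\end{abstract}

\section{Introduction}

Let $f_t$ be the velocity distribution at time $t$ of a spatially homogeneous dilute gas. Boltzmann's $H$-theorem says that $\int f_t\log f_t$ decreases in time, and the equilibria are the Maxwellians
$$
\cM_{u,T}(v)=(2\pi T)^{-d/2}e^{-|v-u|^2/(2T)},\qquad u\in\R^d,\ T>0.
$$
A nonnegative solution is called eternal if it exists for all $t\in\R$, and ancient if it exists for all $t\le0$. A conjecture of Villani \cite[Chapter 1, Section 2.9]{V02} expresses irreversibility in a strong form: the only eternal solutions with finite energy are the equilibria.

Earlier results depend on the exponent $\gamma$ of the relative speed in the collision kernel. For Maxwell molecules ($\gamma=0$), Bobylev and Cercignani \cite{BC2} proved the conjecture in 2002 for solutions with finite moments of all orders; see also Lu \cite{Lu}. They also constructed self-similar eternal solutions of infinite energy \cite{BC1,BC2}, whose stability was studied by Cannone and Karch \cite{CK}. Thus the energy condition cannot be dropped when $\gamma=0$. Lu and Mouhot \cite[Corollary 1.9]{LM} proved the conjecture for a class of hard potentials ($\gamma>0$) with cutoff that includes hard spheres. They used a rate of convergence to equilibrium that depends on the solution only through its mass, momentum and energy.

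For soft potentials ($\gamma<0$) there is no such rate. Carlen, Carvalho and Lu \cite{CCL} showed that energy stored at large velocities can delay convergence as much as one likes. It is therefore conceivable that an ancient solution receives its energy from larger and larger velocities as $t\to-\infty$. We show that this does not happen. We know of no earlier result on the conjecture for the Boltzmann equation with $\gamma<0$.

\subsection{The Boltzmann equation and assumptions}

Let $d\ge2$. For $v,v_*\in\R^d$ and $\sigma\in\mathbb S^{d-1}$, put $z=v-v_*$ and
$$
v'=\frac{v+v_*}2+\frac{|z|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|z|}2\sigma .
$$
With $F=f(v)f(v_*)$ and $F'=f(v')f(v_*')$, the equation is
$$
\partial_tf(v)=\iint B(z,\sigma)(F'-F)\dd\sigma\dd v_*,\qquad B(z,\sigma)=|z|^\gamma b(\cos\theta),
$$
where $\theta$ is the angle between $z$ and $\sigma$. Changing $\sigma$ to $-\sigma$ exchanges $v'$ and $v'_*$, so we may take $b=0$ for $\theta>\pi/2$. Write $\sigma=\cos\theta\,z/|z|+\sin\theta\,\omega$ and
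$$
b(\cos\theta)\dd\sigma=\beta(\theta)\dd\theta\dd\omega,
$$
where ${\rm d}\omega$ is the uniform probability measure on the unit sphere of $z^\perp$.

\begin{assumption}\label{A1}
We have $-4<\gamma<0$, and there are $\nu\in(0,2)$ and $b_0\ge1$ such that
$$
b_0^{-1}\theta^{-1-\nu}\le\beta(\theta)\le b_0\theta^{-1-\nu},\qquad 0<\theta\le\pi/2 .
$$
\end{assumption}

In dimension three, a repulsive force proportional to the distance to the power $-k$ gives $\gamma=(k-5)/(k-1)$ and $\nu=2/(k-1)$; see \cite{V02}. So Assumption \ref{A1} holds in the whole soft range $2<k<5$. From now on
$$
a:=-\gamma\in(0,4).
$$

We write $\la v\ra=(1+|v|^2)^{1/2}$ and $\la\varphi,f\ra=\int\varphi f\dd v$. For a probability density $f$, its moments, entropy and entropy dissipation are
$$
m_p(f)=\int\la v\ra^pf,\qquad H(f)=\int f\log f,\qquad D(f)=\frac14\iiint B\,(F'-F)\log\frac{F'}F .
$$
Unless otherwise indicated, double integrals are in $(v,v_*)$ and triple integrals are in $(v,v_*,\sigma)$. A bar denotes the average over $\omega$. For a function $\varphi$ on $\R^d$, put
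$$
\Delta\varphi=\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*),\qquad
\cL\varphi(v,v_*)=\int_0^{\pi/2}\overline{\Delta\varphi}\ \beta(\theta)\dd\theta .
$$
The weak form of the collision operator is
\begin{equation}\label{Q}
Q(f,\varphi)=\frac12\iint_{S^c}|z|^{-a}\,\cL\varphi\,F-\frac14\iiint_SB\,(F'-F)\,\Delta\varphi,
\qquad S=\{|z|\le1\}.
\end{equation}
The second integral is controlled by $D(f)$, as in Villani's theory of $H$-solutions \cite{V98}. When $a\le2$ one may take $S=\emptyset$ (Lemma \ref{l:test}), which gives the usual weak form.

By an \emph{ancient solution} we mean a measurable family $(f_t,t\le0)$ of probability densities with the following properties.

\begin{assumption}\label{A2}
\begin{description}
\item[(i)] For some $p>\max(\gamma+\nu,0)$, the function $t\mapsto m_p(f_t)$ is bounded on bounded intervals.
\item[(ii)] $H(f_t)<\infty$ for all $t\le 0$. For almost every $s<0$ and every $t\in(s,0]$,
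\begin{equation}\label{Hthm}
H(f_t)+\int_s^tD(f_u)\dd u\le H(f_s).
\end{equation}
\item[(iii)] For all $s<t\le0$ and $\varphi\in C_c^2(\R^d)$,
\begin{equation}\label{weak}
\la\varphi,f_t\ra-\la\varphi,f_s\ra=\int_s^tQ(f_u,\varphi)\dd u .
\end{equation}
\end{description}
\end{assumption}

A moment of order $\gamma+\nu$ makes the first integral in \eqref{Q} converge, and a moment of positive order ensures $H(f)>-\infty$. Solutions with finite, conserved energy satisfy (i) with $p=2$. No bound is required to be uniform as $t\to-\infty$. Since $p$ may be decreased, we fix it once and for all with
$$
\max(\nu-a,0)<p<\nu .
$$

\subsection{Main results}

\begin{theorem}\label{main1}
Under Assumption \ref{A1}, every ancient solution is an equilibrium: there are $u\in\R^d$ and $T>0$ such that $f_t=\cM_{u,T}$ for all $t\le0$.
\end{theorem}

By translating time, the same holds for eternal solutions. The main step is the following statement about the energy.

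\begin{theorem}\label{main2}
Under Assumption \ref{A1}, every ancient solution has finite energy, and its momentum and energy are constant. Moreover, there are $C,\tau>0$ such that
\begin{equation}\label{tail}
\sup_{t\le0}\int_{|v|\ge r}|v|^2f_t(v)\dd v\le Cr^{-\tau},\qquad r\ge1 .
\end{equation}
If $-2\le\gamma<0$, the same conclusions hold for every family of probability measures that satisfies (i) and (iii) of Assumption \ref{A2}, where $S=\emptyset$ in \eqref{Q} and the integrand is zero on $\{z=0\}$.
\end{theorem}

The proof has a parallel in the work of Ren, Song and Zhang \cite{RSZ} on supercritical superprocesses, which goes back to Seneta \cite{Sen} and Heyde \cite{Hey}. There the martingale $e^{-\lambda_0t}\la\phi_0,X_t\ra$ built from the principal eigenfunction $\phi_0$ may fail to be uniformly integrable. The remedy is to replace $e^{-\lambda_0t}\phi_0$ by a family of backward iterates $\eta_t$ of the nonlinear semigroup. Then $\la\eta_t,X_t\ra$ converges with no extra moment condition, and $\eta_t$ is asymptotically proportional to $\phi_0$.

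The fast particles of a gas also branch. When one of them hits a particle that is nearly at rest, its energy is shared between the two. The eigenfunction is $|v|^2$, and the difficulty is again a possible failure of uniform integrability, now as $t\to-\infty$. We construct explicit approximate backward iterates $\eta_t$ for this cascade, such that $\eta_t(v)/|v|^2\to1$ and $\la\eta_t,f_t\ra$ is monotone up to an integrable error. The limit $l_0$ of $\la\eta_t,f_t\ra$ as $t\to-\infty$ is, up to a small error, at most a truncated energy at the final time. On the other hand $l_0$ is at least the full energy. Together these give Theorem \ref{main2}. We borrow the terminology and notation of \cite{RSZ}, but use none of its theorems.

Several tools come from kinetic theory. Lemma \ref{l:pov} is an inequality of Povzner type \cite{Pov}. The control of close collisions by $D(f)$ is due to Villani \cite{V98}. That speeds of order $R$ persist for times of order $R^a$ underlies the lower bounds in \cite{CCL}. Lemma \ref{l:coer} follows the Fourier method of Alexandre, Desvillettes, Villani and Wennberg \cite{ADVW}; see \cite{CS} for related weighted Lebesgue bounds. We prove it here because we need constants that do not depend on the entropy.

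Section 2 estimates the effect of one collision on our test functions, and Section 3 treats the entropy dissipation. The backward iterates are built in Section 4. Theorem \ref{main2} is proved in Section 5 and Theorem \ref{main1} in Section 6. Section 7 discusses what is not covered.

The letters $c$ and $C$ denote positive constants that can vary between lines. They depend on $d$, $B$ and $p$, and in statements about an ancient solution also on that solution. We write $x\asymp y$ if $cy\le x\le Cy$.

\section{Some estimates}

Let $\kappa_\varphi$ be the supremum of $|\nabla^2\varphi|$ on the ball with diameter $[v,v_*]$. The function
$$
y\mapsto\varphi\Big(\frac{v+v_*+|z|y}2\Big)+\varphi\Big(\frac{v+v_*-|z|y}2\Big),\qquad|y|\le1,
$$
is even, so its first and second derivatives are both bounded by $C\kappa_\varphi|z|^2$. Since $|\sigma-z/|z||\le\theta$ and $\bar\sigma=\cos\theta\,z/|z|$, Taylor's formula gives
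\begin{equation}\label{taylor}
|\Delta\varphi|\le C\kappa_\varphi\,\theta|z|^2,\qquad|\overline{\Delta\varphi}|\le C\kappa_\varphi\,\theta^2|z|^2 .
\end{equation}
Subtracting $|v|^2$ from $\varphi$ does not change $\Delta\varphi$.

Let $\cT$ be the space of $C^2$ functions with
$$
\|\varphi\|:=\sum_{j=0}^2\sup_v\la v\ra^{j-p}|\nabla^j\varphi(v)|<\infty .
$$
Call a set of pairs $(v,v_*)$ \emph{invariant} if it is defined by conditions on $|z|$ and $v+v_*$, and $|z|$ is bounded on it. Fix $\zeta\in C_c^\infty(\R^d)$ with $\zeta=1$ on the unit ball.

\begin{lemma}\label{l:test}
Let $\varphi\in\cT$, and let $f$ be a probability density with $m_p(f)+D(f)<\infty$. Then
\begin{equation}\label{Lbound}
\int_0^{\pi/2}|\overline{\Delta\varphi}|\,\beta\dd\theta\le C\|\varphi\|\,(|z|^2\wedge|z|^\nu).
\end{equation}
For every invariant set $S$,
\begin{equation}\label{near}
\iiint_SB\,|F'-F|\,|\Delta\varphi|\le2D(f)^{1/2}\Big(\iiint_SB\,F\,(\Delta\varphi)^2\Big)^{1/2}<\infty .
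\end{equation}
Formula \eqref{Q} holds with any invariant $S$ for which $|z|^{-a}F\int|\overline{\Delta\varphi}|\beta\dd\theta$ is integrable on $S^c$. Finally, an ancient solution satisfies \eqref{weak} for all $\varphi\in\cT$.
\end{lemma}

\pf
Put $\ell=\theta|z|$. If $\ell\ge1$, split $\varphi$ into $\varphi\,\zeta(\cdot/\ell)$, which is bounded by $C\|\varphi\|\ell^p$, and a remainder whose second derivatives are bounded by $C\|\varphi\|\ell^{p-2}$. Together with \eqref{taylor} this gives $|\overline{\Delta\varphi}|\le C\|\varphi\|(\ell^2\wedge\ell^p)$ for all $\ell$. Since $p<\nu<2$, \eqref{Lbound} follows.

We have $4(\sqrt x-\sqrt y)^2\le(x-y)\log(x/y)$. The exchange of pre- and post-collisional variables preserves $S$ and $B\dd\sigma\dd v\dd v_*$, swaps $F$ and $F'$, and changes the sign of $\Delta\varphi$. So the Cauchy--Schwarz inequality gives \eqref{near}. The right side is finite by \eqref{taylor}, because $a<4$.

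If we restrict the integrals to $\theta>1/n$ and $|z|>1/n$, the same exchange shows that the right side of \eqref{Q} equals $\frac12\iiint BF\Delta\varphi$ over this region, whatever the invariant set $S$. Dominated convergence as $n\to\infty$ gives the third assertion. For the last one, apply \eqref{weak} to $\varphi\,\zeta(\cdot/n)$, which is bounded in $\cT$, and use dominated convergence again. The domination comes from \eqref{taylor}--\eqref{near} and $\nu-a<p$.
\eop

These bounds also give $|Q(f,\varphi)|\le C\|\varphi\|(m_p(f)+D(f)^{1/2})$. Hence, if $t\mapsto\varphi_t$ is a $C^1$ curve in $\cT$, an approximation by Riemann sums shows that $\la\varphi_t,f_t\ra$ is locally absolutely continuous, with
\begin{equation}\label{chain}
\frac{\rm d}{{\rm d}t}\la\varphi_t,f_t\ra=\la\partial_t\varphi_t,f_t\ra+Q(f_t,\varphi_t)\quad\mbox{a.e.}
\end{equation}

We will use two truncations of the energy,
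$$
\psi(v)=|v|^2(1+|v|^6)^{-(2+a-\nu)/6},\qquad\chi(v)=|v|^2(1+|v|^6)^{-1/3},
$$
and two weights,
$$
W(v)=|v|^{8-a}\wedge|v|^{\nu-a},\qquad w(v)=|v|^6\wedge|v|^{\nu-a-2}.
$$
Both $\psi$ and $\chi$ belong to $\cT$, and
$$
\psi\asymp|v|^2\wedge|v|^{\nu-a},\qquad\chi\asymp|v|^2\wedge1,\qquad W+w\le C\psi .
$$
For large $|v|$, the quantity $|v|^{\nu-a}$ is the order of the rate at which a particle of velocity $v$ gives kicks of size one to a particle at rest.

\begin{lemma}\label{l:pov}
There is $\delta_0\in(0,1/4)$ such that the following hold for $\varphi\in\{\psi,\chi\}$ and $|v_*|\le|v|$.
\begin{description}
\item[(1)] $|\cL\varphi|\le C|v|^aW(v)$.
\item[(2)] If $|z|\le|v|/2$, then $|\Delta\varphi|\le C\theta|z|^2w(v)$ and $|\overline{\Delta\varphi}|\le C\theta^2|z|^2w(v)$.
\item[(3)] If $|v_*|\le\delta_0(1\wedge|v|)$, then $\cL\varphi\ge c|v|^aW(v)$.
\end{description}
\end{lemma}

\pf
The Hessian of $\varphi(u)-|u|^2$ is $O(|u|^6)$ on bounded sets, so \eqref{taylor} gives (1) and (2) for $|v|\le1$. For $|v|\ge1$, (1) follows from \eqref{Lbound}. If also $|z|\le|v|/2$, then $|u|\asymp|v|$ on the ball with diameter $[v,v_*]$. There $|\nabla^2\psi|\le C|v|^{\nu-a-2}$ and $|\nabla^2\chi|\le C|v|^{-8}$, which proves (2).

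We prove (3) first for $|v|\ge V$, where $V\ge10$ is large. Then $|z|\asymp|v|$. Put $y=v_*'-v_*=v-v'$, so that
$$
|y|=|z|\sin(\theta/2),\qquad\bar y=z\sin^2(\theta/2).
$$
Since $|y|\le|z|/\sqrt2\le\frac45|v|$ and $\varphi\in\cT$, we have $|\overline{\varphi(v')}-\varphi(v)|\le C\theta^2|v|^p$.

Choose $\delta_1>0$ with $\nabla^2\varphi\ge{\rm Id}$ on $\{|u|\le2\delta_1\}$, and take $\delta_0\le\delta_1$. If $|y|\le\delta_1$ and $V$ is large, then
$$
\overline{\varphi(v_*')}-\varphi(v_*)\ge\nabla\varphi(v_*)\cdot\bar y+\tfrac12|y|^2\ge\tfrac14|z|^2\sin^2(\theta/2).
$$
The integral of the right side against $\beta$ over these angles is at least $c|v|^\nu$. The other angles have $\beta$-measure at most $C|v|^\nu$, and for them $\varphi(v'_*)-\varphi(v_*)\ge-\delta_0^2$. Thus
$$
\cL\varphi\ge(c-C\delta_0^2)|v|^\nu-C|v|^p,
$$
with constants independent of $\delta_0$ and $V$. As $p<\nu$, this gives (3) for $|v|\ge V$ once $\delta_0$ is small and $V$ is large.

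Now fix this $V$. The functions $\varphi^s(u)=s^{-8}(\varphi(su)-s^2|u|^2)$, $0<s\le V$, extend smoothly in $(s,u)$ to $s=0$, and $\varphi^0$ is a negative multiple of $|u|^8$. For each $s\in[0,V]$, the ratio $\varphi^s(u)/|u|^2$ is strictly decreasing in $|u|$. A collision of a unit vector $e_1$ with $0$ produces the speeds $\cos(\theta/2)$ and $\sin(\theta/2)$, whose squares add up to one. Therefore $\cL\varphi^s(e_1,0)>0$. By \eqref{taylor} and dominated convergence, $\cL\varphi^s(e_1,u_*)$ is continuous on $\{0\le s\le V,\ |u_*|\le1/2\}$. After decreasing $\delta_0$, it is at least $c$ for $|u_*|\le\delta_0$. Scaling and rotation give $\cL\varphi(v,v_*)\ge c|v|^8$ for $|v|\le V$ and $|v_*|\le\delta_0|v|$.
\eop

\section{Entropy dissipation}

We cannot yet exclude that $f_t$ approaches a Dirac mass as $t\to-\infty$. We therefore keep track of the quantities
$$
A(f)=\iint(1\wedge|z|^2)\la v\ra^{-5}\la v_*\ra^{-5}F,\qquad
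A_R(f)=\iint(1\wedge|z|^2)e^{-(|v|^2+|v_*|^2)/R^2}F .
$$
As functionals of a probability measure, they are weakly continuous and vanish only at Dirac masses. Put $q=2d/(2d-\nu)>1$.

\begin{lemma}\label{l:coer}
Let $f$ be a probability density with $m_p(f)+D(f)<\infty$. For $R\ge1$,
\begin{equation}\label{sob}
A_R(f)\,\big\|\sqrt f\,e^{-|v|^2/(2R^2)}\big\|_{H^{\nu/4}}^2\le CR^a(1+D(f)).
\end{equation}
Moreover,
\begin{align}
A(f)\,\|\la v\ra^{-5}f\|_{L^q}&\le C(1+D(f)),\label{Lq}\\
A(f)\,e^{\nu H(f)/(2d)}&\le C\,m_p(f)^{5/p}(1+D(f)).\label{AH}
\end{align}
\end{lemma}

\pf
Put $h=fe^{-|v|^2/R^2}$, $G=\sqrt h$ and $\mu=\int h\le1$. Write $h_*=h(v_*)$, $h'=h(v')$, and so on. Let $b_n$ and $\beta_n$ be the restrictions of $b$ and $\beta$ to $\theta>1/n$, and let $D_n$ be the dissipation for the kernel $b_n$. The factor $e^{-(|v|^2+|v_*|^2)/R^2}$ is preserved by collisions and is at most $C(R/|z|)^a$. Hence $D_n(h)\le CR^aD(f)$.

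Put $\xi^\pm=(\xi\pm|\xi|\sigma)/2$. In integrals over $(\xi,\sigma)$, the angle $\theta$ is measured from $\xi$. Since $|\xi^+|=|\xi|\cos(\theta/2)$, rotation invariance and scaling give, for $k\ge0$,
\begin{equation}\label{canc}
\iint b_n\,k(\xi^+)\dd\sigma\dd\xi=\int\frac{\beta_n(\theta)\dd\theta}{\cos^d(\theta/2)}\int k(\xi)\dd\xi .
\end{equation}
As $v'=v_*+z^+$, it follows that $b_nh_*h'$ is integrable. So $b_nhh_*\log(h/h')$ is bounded below by an integrable function, and the usual symmetries of the collision integral can be applied. With $x\log(x/y)\ge2(x-\sqrt{xy})$ they give
$$
D_n(h)=\iiint b_nhh_*\log\frac h{h'}\ge2\mu^2\int\beta_n\dd\theta-2\iiint b_nh_*GG'.
$$
Bobylev's identity (see \cite{ADVW}) states that, for $\hat h(\xi)=\int e^{-i\xi\cdot v}h\dd v$,
$$
\iiint b_nh_*GG'=(2\pi)^{-d}\iint b_n\,\hat h(\xi^-)\hat G(\xi^+)\hat G(-\xi)\dd\sigma\dd\xi .
$$
We have $2|\hat h(\xi^-)\hat G(\xi^+)\hat G(-\xi)|\le\mu|\hat G(\xi^+)|^2+\mu^{-1}|\hat h(\xi^-)|^2|\hat G(\xi)|^2$. Apply \eqref{canc} to the first term, use $\int(\cos^{-d}(\theta/2)-1)\beta\dd\theta<\infty$, and let $n\to\infty$. We obtain
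\begin{equation}\label{four}
\iint b\,\big(\mu^2-|\hat h(\xi^-)|^2\big)|\hat G(\xi)|^2\dd\sigma\dd\xi\le CR^a(1+D(f)).
\end{equation}
Here $\mu^2-|\hat h(\xi^-)|^2=\iint(1-\cos(\xi^-\cdot z))hh_*$.

We next show that, with $\rho=|\xi||z|$,
\begin{equation}\label{symbol}
\int b\,(1-\cos(\xi^-\cdot z))\dd\sigma\ge c\,(\rho^2\wedge\rho^{\nu/2}).
\end{equation}
Let $\alpha=|\xi\cdot z|/\rho$ and $P(\theta)=\rho\,(\alpha\theta^2+\sqrt{1-\alpha^2}\,\theta)$. Then $P(\theta)\ge\rho\theta^2$ for $\theta\le1$. From $\xi^-=\xi\sin^2(\theta/2)-\frac12|\xi|\sin\theta\,\omega$ we get
$$
|\xi^-\cdot z|\le P(\theta)\wedge\rho,\qquad\overline{(\xi^-\cdot z)^2}\ge cP(\theta)^2 .
$$
If $\rho\le1$, integrate over $\theta\in[1/2,1]$ to get \eqref{symbol}. If $\rho>1$, there is $\theta_0\le\rho^{-1/2}$ with $P(\theta_0)=1$. On $[\theta_0/2,\theta_0]$ we have $1/4\le P\le1$, so these angles contribute at least $c\theta_0^{-\nu}\ge c\rho^{\nu/2}$. This proves \eqref{symbol}.

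For $|\xi|\ge1$, the right side of \eqref{symbol} is at least $c|\xi|^{\nu/2}(1\wedge|z|^2)$. Since $A_R(f)\le1$ and $\|G\|_{L^2}\le1$, \eqref{four} yields \eqref{sob}.

By the embedding $H^{\nu/4}\subset L^{2q}$ and the monotonicity of $A_R$ in $R$,
$$
A_R(f)\,\|f{\bf 1}_{|v|\le2^jR}\|_{L^q}\le C(2^jR)^a(1+D(f)),\qquad j\ge0 .
$$
Summing over dyadic shells gives $A_R(f)\|\la v\ra^{-5}f\|_{L^q}\le CR^a(1+D(f))$. Since $A(f)\le C\sum_{j\ge0}2^{-5j}A_{2^j}(f)$, we get \eqref{Lq}. Finally, by Jensen's inequality,
\begin{align*}
(q-1)H(f)&=\int f\log\big(f^{q-1}\la v\ra^{-5q}\big)+5q\int f\log\la v\ra\\
&\le q\log\|\la v\ra^{-5}f\|_{L^q}+\frac{5q}p\log m_p(f).
\end{align*}
As $(q-1)/q=\nu/(2d)$, \eqref{AH} follows from \eqref{Lq}.
\eop

Put $\kappa=(4-a)/5$ and $\tau=p(4-a)/128$, and fix $\epsilon>0$ with
\begin{equation}\label{eps}
\Big(\frac4\kappa+10+\frac{25}p\Big)\epsilon\le\tau,\qquad10\epsilon\le2-p .
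\end{equation}
In particular $\epsilon\le\kappa/4$ and $5\epsilon/p\le1/2$. The rest of this section is needed only for $a>2$. Set $g(f)=0$ if $a\le2$, and
$$
g(f)=D(f)^{1/2}(1+D(f))^\epsilon e^{-\epsilon\nu H(f)/(2d)}\qquad\mbox{if }a>2 .
$$
For $a>2$, \eqref{AH} gives
\begin{equation}\label{DA}
D(f)^{1/2}A(f)^\epsilon\le C\,g(f)\,m_p(f)^{5\epsilon/p}.
\end{equation}
Unlike $D$, the quantity $g$ can be bounded along an ancient solution with no information on the growth of the entropy.

\begin{lemma}\label{l:g}
For an ancient solution and any interval $I\subset(-\infty,0]$ of length $|I|\ge1$,
$$
\int_Ig(f_t)\dd t\le C|I|^{1/2}.
$$
\end{lemma}

\pf
Let $y(t)=\int_t^0D(f_s)\dd s$. By \eqref{Hthm}, $H(f_t)\ge H(f_0)+y(t)$ for a.e.\ $t$, so
$$
g(f_t)\le C\big(D(f_t)^{1/2}+D(f_t)^{1/2+\epsilon}\big)e^{-cy(t)} .
$$
Since $y'=-D(f_t)$, we have $\int_{-\infty}^0D(f_t)e^{-cy(t)}\dd t\le1/c$. For $\alpha\in[1/2,1]$, H\"older's inequality then gives $\int_ID(f_t)^\alpha e^{-cy(t)}\dd t\le C|I|^{1-\alpha}\le C|I|^{1/2}$.
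\eop

\begin{lemma}\label{l:mom}
If $a>2$, an ancient solution satisfies $m_p(f_t)\le C(1+|t|)$ for all $t\le0$.
\end{lemma}

\pf
Take $\varphi=\la v\ra^p$ in \eqref{Q}. The first integral is bounded, by \eqref{Lbound} and $\nu<a$. On $\{|z|\le1\}$ we have $|\Delta\varphi|\le C\theta|z|^2\la v\ra^{p-2}$ and, by \eqref{eps},
$$
|z|^{4-a}\la v\ra^{2p-4}\le C\big(|z|^2\la v\ra^{-5}\la v_*\ra^{-5}\big)^{2\epsilon}.
$$
So \eqref{near}, Jensen's inequality and \eqref{DA} give, for a.e.\ $t$,
$$
|Q(f_t,\varphi)|\le C+CD(f_t)^{1/2}A(f_t)^\epsilon\le C+Cg(f_t)\,m_p(f_t)^{1/2}.
$$
For $s\ge1$, the number $m^*=\sup_{-s\le t\le0}m_p(f_t)$ is finite. By Lemma \ref{l:g} it satisfies $m^*\le m_p(f_0)+Cs+C\sqrt{sm^*}$. Hence $m^*\le Cs$.
\eop

\section{Backward iterates}

For a function $\varphi$ and $R\ge1$, write $\varphi_R(v)=R^2\varphi(v/R)$. Thus $\psi_R$ and $\chi_R$ increase to $|v|^2$ as $R\to\infty$. Put
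$$
e(R,f)=R^{-\tau}\big(R^{-a}+R^{-a/2}g(f)\big).
$$
The next proposition says that, if most particles are much slower than $R$, energy flows downward through the level $R$ at a rate comparable to $R^{-a}\la W_R,f\ra$, up to a small error.

\begin{proposition}\label{p:flux}
There is $c_0>0$ with the following property. Let $f$ be a probability density with $m_p(f)$, $H(f)$ and $D(f)$ finite. Let $R\ge1$, $1\le L\le R^{2-p/2}$ and $\la\psi_R,f\ra\le L$. If $a>2$, suppose also that $m_p(f)\le R^5$. Then, for $\varphi\in\{\psi,\chi\}$,
\begin{align}
Q(f,\varphi_R)&\ge\big(c_0-CR^{-2}\la\chi_R,f\ra\big)R^{-a}\la W_R,f\ra-CL\,e(R,f),\label{low}\\
Q(f,\varphi_R)&\le CLR^{-a}+CL\,e(R,f).\label{up}
\end{align}
\end{proposition}

\pf
We work with the rescaled density $\tilde f(v)=R^df(Rv)$ and with $\tilde F=\tilde f(v)\tilde f(v_*)$. Put
$$
X=\la\psi,\tilde f\ra,\qquad Y=\la\chi,\tilde f\ra,\qquad Z=\la W,\tilde f\ra .
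$$
Then $Z\le CX$ and $X\le LR^{-2}\le R^{-p/2}$. Let $\delta=\frac14R^{-p/16}$. In the rescaled variables, take
$$
S=\emptyset\ \mbox{ if }a\le2,\qquad S=\{|z|\le\delta(1\wedge|v+v_*|)\}\ \mbox{ if }a>2 .
$$
This set is invariant and symmetric in $(v,v_*)$. On $S\cap\{|v_*|\le|v|\}$ we have $|z|\le|v|/2$.

\emph{Step 1: the integral over $S^c$.} We claim that on $S^c\cap\{|v_*|\le|v|\}$,
\begin{equation}\label{pt}
|z|^{-a}|\cL\varphi|\le CW(v)+C\delta^{-2}\psi(v)^{3/4}\psi(v_*)^{3/4}.
\end{equation}
For $|z|>|v|/2$ this is Lemma \ref{l:pov}(1). For $|z|\le|v|/2$, Lemma \ref{l:pov}(2) bounds the left side by $C|z|^{2-a}w(v)$. If $a\le2$, this is at most $CW(v)$. If $a>2$, then $|z|\ge\delta(1\wedge|v|)$, so
$$
|z|^{2-a}w(v)\le\delta^{-2}\big(|v|^{8-a}\wedge|v|^{\nu-a-2}\big)\le C\delta^{-2}\psi(v)^{3/2},
$$
where we used $a<4$. Since $\psi(v)\asymp\psi(v_*)$ in this region, \eqref{pt} follows. The same argument bounds $|z|^{-a}\int|\overline{\Delta\varphi}|\beta\dd\theta$, so Lemma \ref{l:test} allows this choice of $S$. By scaling, \eqref{near} and Lemma \ref{l:pov}(2),
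\begin{equation}\label{split}
\big|Q(f,\varphi_R)-R^{2-a}I_1\big|\le CR^{2-a/2}D(f)^{1/2}I_2^{1/2},
\end{equation}
where
$$
I_1=\frac12\iint_{S^c}|z|^{-a}\cL\varphi\,\tilde F,\qquad
I_2=\iint_{S\cap\{|v_*|\le|v|\}}|z|^{4-a}w(v)^2\tilde F .
$$
By \eqref{pt} and Jensen's inequality, $I_1\le CZ+C\delta^{-2}X^{3/2}$.

For a lower bound, let $\Gamma=\{|v_*|<\delta_0(1\wedge|v|)\}$. On $\Gamma$ we have $\frac34|v|\le|z|\le2|v|$. So $\Gamma\subset S^c$, and $|z|^{-a}\cL\varphi\ge cW(v)$ on $\Gamma$ by Lemma \ref{l:pov}(3). Use this on $\Gamma$ and on its mirror image, and use \eqref{pt} elsewhere. This gives
$$
I_1\ge cZ-C\iint_{\Gamma^c}W(v)\tilde F-C\delta^{-2}X^{3/2}.
$$
On $\Gamma^c$ there are two cases. If $|v_*|\ge\delta_0$, then $\chi(v_*)\ge c$. Otherwise $|v|<1$ and $|v|\le|v_*|/\delta_0$, so $W(v)\le|v|^4\le C\psi(v)\psi(v_*)$. Hence
$$
I_1\ge(c_0-CY)Z-CX^2-C\delta^{-2}X^{3/2}.
$$
Moreover,
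$$
R^{2-a}\big(X^2+\delta^{-2}X^{3/2}\big)\le CLR^{-a-p/8}\le CLR^{-a-\tau}.
$$
If $a\le2$, then $I_2=0$ and both inequalities are proved.

\emph{Step 2: the integral over $S$, for $a>2$.} Since $w\le C\psi$ and $|v_*|\asymp|v|$ on $S$, we have $I_2\le C\delta^{4-a}X^2$. On the domain of $I_2$ we also have $|z|\le1$ and $w(v)\le C\la v\ra^{-2}$. As $2\kappa\le4-a$ and $10\kappa\le4$,
$$
|z|^{4-a}w(v)^2\le C\big(|z|^2\la v\ra^{-10}\big)^\kappa
\le C\big(R^{10}(1\wedge|Rz|^2)\la Rv\ra^{-5}\la Rv_*\ra^{-5}\big)^\kappa .
$$
So $I_2\le C(R^{10}A(f))^\kappa$ by Jensen's inequality. We take a geometric mean of the two bounds. Since $2\epsilon/\kappa\le1/2$ and $L\ge1$,
\begin{align*}
I_2^{1/2}&\le C\big(\delta^{(4-a)/2}LR^{-2}\big)^{1-2\epsilon/\kappa}\big(R^{10}A(f)\big)^\epsilon\\
&\le C\delta^{(4-a)/4}LR^{-2}R^{(4/\kappa+10)\epsilon}A(f)^\epsilon .
\end{align*}
Now $\delta^{(4-a)/4}\le R^{-2\tau}$, and $D(f)^{1/2}A(f)^\epsilon\le Cg(f)R^{25\epsilon/p}$ by \eqref{DA}. By \eqref{eps}, the right side of \eqref{split} is therefore at most $CLR^{-a/2-\tau}g(f)$.
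\eop

We now let the truncation level grow, going back in time, at the speed of the cascade. Let $\lambda\in(0,1]$ be a constant, to be fixed in Proposition \ref{p:mono}.

\begin{definition}
For $t_0\le0$ and $r\ge1$, put $R(t)=(r^a+\lambda(t_0-t))^{1/a}$ for $t\le t_0$. The approximate backward iterates issued from $(t_0,r)$ are
$$
\eta_t=\Big(1-\frac{r^2}{2R(t)^2}\Big)\psi_{R(t)}+\frac{r^2}{2R(t)^2}\,\chi_{R(t)},\qquad t\le t_0 .
$$
\end{definition}

The term with $\chi$ controls the fraction of fast particles, and so keeps the coefficient in \eqref{low} positive. Note that $\eta_t(v)/|v|^2\to1$ locally uniformly as $t\to-\infty$; compare \cite[Lemma 4.6]{RSZ}.

\begin{lemma}\label{l:eta}
With $R=R(t)$, and with constants independent of $t$, $t_0$, $r$ and $\lambda$:
\begin{description}
\item[(1)] $\eta_t\le|v|^2$, $\psi_R\le2\eta_t$ and $R^{-2}\chi_R\le2r^{-2}\eta_t$;
\item[(2)] $|\partial_t\eta_t|\le C\lambda R^{-a}W_R$;
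\item[(3)] for each $N\ge1$ there is $C_N$ such that $\psi_{NR}\le\eta_t+C_NW_R$.
\end{description}
\end{lemma}

\pf
Part (1) holds because $R\ge r$. With $u=v/R$,
$$
\partial_t\eta_t(v)=-\frac\lambda aR^{-a}\Big[\Big(R^2-\frac{r^2}2\Big)(2\psi-u\cdot\nabla\psi)(u)+\frac{r^2}2(2\psi-u\cdot\nabla\chi)(u)\Big].
$$
Both $2\psi-u\cdot\nabla\psi$ and $2\psi-u\cdot\nabla\chi$ are $O(|u|^8)$ for $|u|\le1$ and $O(|u|^{\nu-a})$ for $|u|\ge1$. This gives (2). For $|u|\le1$ we have $\psi_{NR}(v)\le|v|^2\le\eta_t(v)+CR^2|u|^8$, and for $|u|\ge1$ we have $\psi_{NR}(v)\le C_NR^2|u|^{\nu-a}$. This gives (3).
\eop

Fix an ancient solution, and put
$$
U(t)=\la\eta_t,f_t\ra,\qquad L=4(1+U(t_0)).
$$
We call $(t_0,r)$ \emph{admissible} if $L\le r^{2-p/2}$ and if, in the case $a>2$, $m_p(f_t)\le R(t)^5$ for all $t\le t_0$.

\begin{proposition}\label{p:mono}
There are $\lambda\in(0,1]$, $r_*\ge1$ and $C$ such that the following holds for every admissible pair $(t_0,r)$ with $r\ge r_*$. The limit $l_0=\lim_{t\to-\infty}U(t)$ exists, and
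\begin{equation}\label{l0}
l_0\le U(t_0)+CLr^{-\tau}\le\tfrac38L .
\end{equation}
Moreover, there is a sequence $t_n\to-\infty$ with $\la W_{R(t_n)},f_{t_n}\ra\to0$.
\end{proposition}

\pf
Suppose that $U\le L/2$ on $[s,t_0]$. By Lemma \ref{l:eta}(1), on this interval
$$
\la\psi_{R(t)},f_t\ra\le L\le R(t)^{2-p/2},\qquad R(t)^{-2}\la\chi_{R(t)},f_t\ra\le r^{-p/2}.
$$
So \eqref{low} applies to $\psi_{R(t)}$ and $\chi_{R(t)}$ for a.e.\ $t$, and hence to their convex combination $\eta_t$. By \eqref{chain} and Lemma \ref{l:eta}(2),
\begin{equation}\label{Uprime}
U'(t)\ge\big(c_0-Cr^{-p/2}-C\lambda\big)R(t)^{-a}\la W_{R(t)},f_t\ra-CL\,e(R(t),f_t).
\end{equation}
Fix $\lambda$ so small, and take $r_*$ so large, that the bracket is at least $c_0/2$.

For $n\ge0$, the set where $2^nr^a\le R(t)^a<2^{n+1}r^a$ is an interval of length $2^nr^a/\lambda\ge1$. By Lemma \ref{l:g}, the integral of $e(R(t),f_t)$ over it is at most $C2^{-n\tau/a}r^{-\tau}$. Thus
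\begin{equation}\label{errint}
\int_{-\infty}^{t_0}e(R(t),f_t)\dd t\le Cr^{-\tau}.
\end{equation}
Integrating \eqref{Uprime} and increasing $r_*$, we find
\begin{equation}\label{Uint}
U(s)+\frac{c_0}2\int_s^{t_0}R(t)^{-a}\la W_{R(t)},f_t\ra\dd t\le U(t_0)+CLr^{-\tau}\le\tfrac38L .
\end{equation}
Since $U$ is continuous and $U(t_0)<L/4$, it never reaches $L/2$. So \eqref{Uprime} holds for a.e.\ $t\le t_0$, and \eqref{Uint} for all $s\le t_0$. By \eqref{errint}, the negative part of $U'$ is integrable. As $U\ge0$, the limit $l_0$ exists, and it satisfies \eqref{l0}. The last assertion follows from \eqref{Uint}, because $\int_{-\infty}^{t_0}R(t)^{-a}\dd t=\infty$.
\eop

\section{Finiteness of the energy}

We first show that the limit $l_0$ accounts for all of the energy.

\begin{proposition}\label{p:energy}
In the setting of Proposition \ref{p:mono}, $\la|v|^2,f_t\ra\le l_0$ for every $t\le t_0$.
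\end{proposition}

\pf
Fix $N\ge1$. Put $\rho_n=NR(t_n)$ and $E_n(t)=\la\psi_{\rho_n},f_t\ra$ for $t\in[t_n,t_0]$. By Lemma \ref{l:eta}(3) and the choice of $t_n$,
$$
\limsup_{n\to\infty}E_n(t_n)\le l_0\le\tfrac38L .
$$
We have $L\le\rho_n^{2-p/2}$ and, if $a>2$, $m_p(f_t)\le\rho_n^5$ on $[t_n,t_0]$. So \eqref{up} applies with $R=\rho_n$ as long as $E_n\le L$. For large $n$ we have $1\le t_0-t_n\le\lambda^{-1}N^{-a}\rho_n^a$. Hence Lemma \ref{l:g} gives, up to the first time that $E_n$ reaches $L$,
$$
E_n(t)\le E_n(t_n)+CL\big(N^{-a}+\rho_n^{-\tau}\big),
$$
with $C$ independent of $N$ and $n$. If $N$ and then $n$ are large, the right side is less than $L$, and so the inequality holds on all of $[t_n,t_0]$. Letting $n\to\infty$, Fatou's lemma gives $\la|v|^2,f_t\ra\le l_0+CLN^{-a}$. Now let $N\to\infty$.
\eop

\noindent\textbf{Proof of Theorem \ref{main2}:}
First take $t_0=0$. Since $\psi+\chi\le C|v|^p$, we have $U(0)\le Cr^{2-p}m_p(f_0)$. If $a>2$, Lemma \ref{l:mom} gives $m_p(f_t)\le CR(t)^a$, with $C$ independent of $r$. Therefore $(0,r)$ is admissible for large $r$, and Proposition \ref{p:energy} shows that
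$$
E:=\sup_{t\le0}\la|v|^2,f_t\ra<\infty .
$$

Let $\varphi$ be $|v|^2$ or a coordinate of $v$. The functions $\varphi_n=\varphi\,\zeta(\cdot/n)$ have uniformly bounded second derivatives, and for fixed $(v,v_*)$ we have $\Delta\varphi_n=0$ when $n$ is large. By \eqref{taylor}, \eqref{near} and $E<\infty$, we may pass to the limit in \eqref{weak}. So momentum and energy are constant.

Now $U(t_0)\le E$ and $m_p(f_t)\le1+E$. Hence there is $r_1\ge r_*$ such that $(t_0,r)$ is admissible for all $t_0\le0$ and $r\ge r_1$. By \eqref{l0} and Proposition \ref{p:energy},
$$
\la|v|^2-\eta_{t_0},f_{t_0}\ra\le C(1+E)r^{-\tau}.
$$
Since $\eta_{t_0}=(\psi_r+\chi_r)/2$, we have $|v|^2-\eta_{t_0}\ge\frac12(1-2^{-1/3})|v|^2{\bf 1}_{|v|\ge r}$. This proves \eqref{tail} for $r\ge r_1$. For $r<r_1$ it follows from $E<\infty$.

Finally, let $a\le2$. Then we can take $S=\emptyset$ throughout, and $g=0$. The terms containing $D$ disappear, and Section 3 is not used. The remaining arguments are pointwise estimates integrated against $f_t$ or $f_t\otimes f_t$, and they apply without change to probability measures.
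\eop

\section{Stationarity}

With Theorem \ref{main2} at hand, we find a sequence of times tending to $-\infty$ along which the solution converges to an equilibrium. The $H$-theorem then carries this information forward.

\begin{lemma}\label{l:D}
An ancient solution satisfies $\inf_{t\le0}A(f_t)>0$, $\inf_{t\le0}A_1(f_t)>0$ and
$$
\int_{-\infty}^0D(f_t)\dd t<\infty .
$$
\end{lemma}

\pf
By Theorem \ref{main2}, the weak closure of $\{f_t:t\le0\}$ is a compact set of probability measures, all with the same variance as $f_0$. This variance is positive because $f_0$ is a density. So the set contains no Dirac mass, and $A$ and $A_1$ have positive minima on it.

Put $y(s)=\int_{-s}^0D(f_t)\dd t$, which is finite and nondecreasing. By \eqref{AH} and \eqref{Hthm},
$$
1+y'(s)\ge c\,e^{\nu H(f_{-s})/(2d)}\ge c\,e^{\nu y(s)/(2d)}\quad\mbox{for a.e. }s>0 .
$$
If $y$ were unbounded, we would have $y'\ge ce^{\nu y/(2d)}$ for a.e.\ large $s$. The positive function $e^{-\nu y/(2d)}$ would then have derivative at most $-c$ on a half-line, which is impossible.
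\eop

\noindent\textbf{Proof of Theorem \ref{main1}:}
Let $\cM$ be the Maxwellian with the same momentum and energy as the solution. By Lemma \ref{l:D}, we can choose $s_n\to-\infty$ such that \eqref{Hthm} holds with $s=s_n$ and such that $f^n:=f_{s_n}$ satisfies $D(f^n)\to0$. By \eqref{sob} and \eqref{Lq},
\begin{equation}\label{cpt}
\sup_n\Big(\big\|\sqrt{f^n}\,e^{-|v|^2/2}\big\|_{H^{\nu/4}}+\|\la v\ra^{-5}f^n\|_{L^q}\Big)<\infty .
\end{equation}
By Rellich's theorem and \eqref{tail}, a subsequence converges a.e.\ and in $L^1(\la v\ra^2{\rm d}v)$ to a probability density $f^\infty$. Fatou's lemma gives $D(f^\infty)=0$. Thus
$$
f^\infty(v')f^\infty(v'_*)=f^\infty(v)f^\infty(v_*)
$$
for a.e.\ $(v,v_*,\sigma)$ with $\theta\le\pi/2$, and by the symmetry $\sigma\mapsto-\sigma$ also without this restriction. It is classical that a probability density of finite energy with this property is a Maxwellian (see \cite{V02}). Hence $f^\infty=\cM$.

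Next, $\log^+f^n\le C\log^+\big((f^n)^{q-1}\la v\ra^{-5q}\big)+C\log\la v\ra$. So by \eqref{cpt},
$$
\int f^n(\log^+f^n)^2\le C\|\la v\ra^{-5}f^n\|_{L^q}^q+Cm_2(f^n)\le C .
$$
It follows that $\int_\Omega f^n\log^+f^n\le C(\int_\Omega f^n)^{1/2}$ for every Borel set $\Omega$. By Vitali's theorem, $f^n\log^+f^n\to\cM\log^+\cM$ in $L^1$. Applying Fatou's lemma to the negative part of $f^n\log f^n$, we get $\limsup_nH(f^n)\le H(\cM)$.

By \eqref{Hthm}, $H(f_t)\le H(\cM)$ for every $t\le0$. Since $f_t$ and $\cM$ have the same mass, momentum and energy,
$$
\int f_t\log\frac{f_t}{\cM}=H(f_t)-H(\cM)\le0 .
$$
A relative entropy is positive unless the two densities agree. Therefore $f_t=\cM$.
\eop

\section{Concluding remarks}

For soft potentials without cutoff, we have shown that no solution other than a Maxwellian can be continued to all negative times within the class of Assumption \ref{A2}, whether its energy is finite or not. The condition $\gamma<0$ is essential. It gives the cascade from speed $R$ a duration of order $R^{a}$, and it makes the exponent $\nu-a$ in $\psi$ smaller than $\nu$. At $\gamma=0$ the conclusion of Theorem \ref{main2} is false, as the examples in \cite{BC2} show.

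Soft potentials with angular cutoff are not covered. We used the angular singularity in Lemma \ref{l:pov}(3), where very fast particles heat the slow ones through grazing collisions, and in Lemma \ref{l:coer}. For measure solutions with $-2\le\gamma<0$ and no entropy inequality, we have proved the conclusions of Theorem \ref{main2}, but not stationarity.

\end{document}
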